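\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathfrak D}
\newcommand{\p}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\rH}{\mathrm H}
\newcommand{\rC}{\mathrm C}
\newcommand{\bH}{\mathbf H}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Alb}{Alb}
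\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The Hodge conjecture for Kuga varieties]
{Special subvarieties and the Hodge conjecture for Kuga varieties over ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bergeron, Millson and Moeglin proved the Hodge and Tate conjectures for cycles of dimension or codimension at most $n/3$ on compact congruence quotients of the complex $n$-ball defined by hermitian forms. We treat the Kuga varieties over these quotients, with any number of fiber factors. We show that their homology of type $(p,q)$ comes from abelian varieties with complex multiplication, through algebraic correspondences, whenever $p+q+\max\{p,q\}\leq n$. Combined with the recent proof of the Hodge conjecture for such abelian varieties, this gives the Hodge and Tate conjectures for cycles of dimension at most $n/3$ on the Kuga varieties, a range of the generalized Hodge conjecture, and the Tate conjecture for cycles of dimension at most $n/4$ on their good reductions. The main step is a Lefschetz theorem: in degrees at most $n$, the homology of a Kuga variety is generated by products of special subvarieties of the base with constant abelian subvarieties of the fibers.
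\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fiber powers of universal abelian schemes entered number theory in the 1960s, as a way of placing automorphic forms of higher weight in the cohomology of projective varieties \cite{Kug64}. These \emph{Kuga varieties} have since been a testing ground for the conjectures of Hodge and Tate, because their cohomology can be computed by automorphic methods.

Most of what is known about their cycles concerns bases of small dimension. Gordon \cite{Gor93} proved the generalized Hodge conjecture for Kuga varieties over modular curves; for other bases of small dimension, see Arapura \cite{Ara22} and Cheng \cite{Che23}. For ball quotients of large dimension $n$, the best result concerns the base alone: Bergeron, Millson and Moeglin \cite{BMM16} proved the Hodge and Tate conjectures for cycles of dimension or codimension at most $n/3$. To pass to a Kuga variety, one has to represent Hodge classes with coefficients in nontrivial local systems. Such classes occur in odd as well as even degrees over the base (Remark \ref{re:odd}), whereas special cycles with coefficients only give classes of even degree.

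In this article we prove both conjectures for cycles of dimension at most $n/3$ on Kuga varieties over such ball quotients. The bound does not depend on the number of fiber factors.

\subsection{A Lefschetz theorem for Kuga varieties}

Let $E$ be a CM field whose maximal totally real subfield $F$ is not $\Q$. Let $V$ be a hermitian space over $E$ of dimension $n+1\geq 2$, of signature $(n,1)$ at one real place of $F$ and positive definite at the others. A neat congruence subgroup $\Gamma$ of $\SU(V)$ defines a compact quotient $X$ of the complex $n$-ball. For a suitable CM type $\Phi$ of $E$, there is an abelian scheme $A_\Phi\to X$ of PEL type whose fibers have first homology $V$ (Construction \ref{co:abelian}). By a \emph{Kuga variety} over $X$ we mean a product
\[
Y=A_{\Phi_1}\times_X\cdots\times_XA_{\Phi_m}\times B,
\]
where $m\geq0$ and $B$ is an abelian variety with complex multiplication (CM).

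A totally positive definite subspace $L\subseteq V$ of dimension $j$ defines a special subvariety $Z_L\to X$, which is a ball quotient of dimension $n-j$. Over $Z_L$ the fibers of $Y$ contain a constant CM abelian variety $B_L$, so that we have a morphism $Z_L\times B_L\to Y$ (Construction \ref{co:special}).

\begin{theorem}[Theorem \ref{th:lefschetz}]\label{th:intro_lefschetz}
For every $w\leq n$, the map
\[
\bigoplus_{j=0}^w\ \bigoplus_{\dim L=j}\rH_{w-j}(Z_L,\Q)\otimes\rH_j(B_L,\Q)\longrightarrow\rH_w(Y,\Q)
\]
is surjective.
\end{theorem}

For the proof, let $R$ be the $j$-th homology of the fibers. We attach to $Z_L$ a special class with coefficients in $\End(R)$, the coefficient being the projector onto $\rH_j(B_L)$. Its average under Hecke translation is the $j$-th power of the K\"ahler class times an endomorphism of $R$. We show that this endomorphism is invertible, and conclude by the hard Lefschetz theorem.

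Averaging the class of a special subvariety is Venkataramana's method \cite{Ven01} for proving Lefschetz properties of Shimura varieties. Special cycles with coefficients were studied by Funke and Millson \cite{FM06}, and in \cite{BMM17}. Their algebraic realization on unitary Shimura varieties, through homomorphisms from a CM abelian variety to the universal one, appears in \cite[\S3]{Liu26}.

\subsection{Results on algebraic cycles}

For a smooth projective complex variety $Y$, let $\rC_w(Y)\subseteq\rH_w(Y,\Q)$ be the subspace spanned by the images of the homology of CM abelian varieties under algebraic correspondences. Write $\rH_{p,q}(Y)$ for the dual of $\rH^{p,q}(Y)$.

\begin{theorem}[Theorem \ref{th:main}]\label{th:intro_main}
Let $Y$ be a Kuga variety over $X$. If $p+q+\max\{p,q\}\leq n$, then $\rH_{p,q}(Y)$ is contained in $\rC_{p+q}(Y)\otimes\C$.
\end{theorem}

The Hodge conjecture for CM abelian varieties was proved in the recent preprint \cite{OAI26}. With this input, recalled in Theorem \ref{th:cm}, we obtain the following.

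\begin{corollary}[Corollary \ref{co:hodge}]
Let $Y$ be a Kuga variety over $X$.
\begin{enumerate}
\item If $3k\leq n$, then every Hodge class in $\rH_{2k}(Y,\Q)$ is algebraic.
\item More generally, if $w+s\leq n$, then every sub-Hodge structure of $\rH_w(Y,\Q)$ whose types $(p,q)$ satisfy $p,q\leq s$ is supported on a closed algebraic subset of dimension at most $s$.
\end{enumerate}
\end{corollary}

\begin{corollary}[Corollary \ref{co:tate}]
Let $Y_0$ be a model over a number field of a Kuga variety over $X$.
\begin{enumerate}
\item If $3k\leq n$, then the Tate conjecture holds for $k$-dimensional cycles on $Y_0$.
\item If $4k\leq n$, then the Tate conjecture holds for $k$-dimensional cycles on every smooth projective reduction of $Y_0$.
\end{enumerate}
\end{corollary}

When $Y=X$, the statements in characteristic zero are those of \cite{BMM16}. For $m\geq1$ and $k\geq2$ they are, to our knowledge, new.

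\begin{remark}
Theorem \ref{th:intro_lefschetz} uses only Hodge theory. Theorem \ref{th:intro_main} also uses a theorem of \cite{BMM16} on theta lifts, which rests on the endoscopic classification for unitary groups, and the fact that the Albanese varieties of our ball quotients have complex multiplication \cite{MR92,Liu21}. The preprint \cite{OAI26} is used only in the corollaries.
\end{remark}

\begin{remark}
We do not prove the Hodge conjecture for $Y$ in all degrees. In particular, in \emph{codimension} at most $n/3$ we only show that Hodge classes are motivated, and hence absolute Hodge (Corollary \ref{co:motivated}). In codimension two, algebraicity would require cycles on the generic fiber of $Y\to X$ representing certain normal functions, and our method does not construct these.
\end{remark}

\subsection{Structure of the article}

Chapter \ref{ss:2} contains the geometry. We define Kuga varieties in \S\ref{ss:kuga}, compute the average of a special class in \S\ref{ss:average}, and deduce the Lefschetz theorem in \S\ref{ss:lefschetz}.

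Chapter \ref{ss:3} deals with constant coefficients. We recall the input from theta lifting in \S\ref{ss:theta}, make an archimedean computation in \S\ref{ss:fock}, and express classes of low degree through one-forms in \S\ref{ss:oneforms}.

Chapter \ref{ss:4} combines the two. We prove Theorem \ref{th:intro_main} in \S\ref{ss:cm} and its consequences in \S\ref{ss:hodge} and \S\ref{ss:tate}.

\subsection{Notation and conventions}

\begin{itemize}
\item Let $v_0$ be the real place of $F$ at which $V$ is indefinite, and fix $\tau_0\colon E\to\C$ above it. For $\tau\colon E\to\C$, put $V_\tau\coloneqq V\otimes_{E,\tau}\C$.

\item Put $G\coloneqq\Res_{F/\Q}\SU(V)$, and let $\D$ be the ball of negative lines in $V_{\tau_0}$. A \emph{level} is a neat congruence subgroup $\Gamma\subseteq G(\Q)$. As $F\neq\Q$, the quotient $X_\Gamma\coloneqq\Gamma\backslash\D$ is smooth and projective. Its canonical class $\kappa$ is ample and compatible with change of level.

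\item A representation of $G$ and the local systems that it defines are denoted by the same letter.

\item For $Y$ smooth projective of dimension $N$, Poincar\'e duality identifies $\rH_w(Y,\Q)$ with $\rH^{2N-w}(Y,\Q)$, and $\rH_{p,q}(Y)$ with $\rH^{N-p,N-q}(Y)$. We omit Tate twists in singular homology. A \emph{Hodge class} in $\rH_{2k}(Y,\Q)$ is a rational class of type $(k,k)$.

\item Algebraic cycles have rational coefficients. A point counts as a CM abelian variety.
\end{itemize}

\section{Special subvarieties of Kuga varieties}\label{ss:2}

The goal of this chapter is Theorem \ref{th:intro_lefschetz}. We fix a level $\Gamma$ and a $\Gamma$-stable $O_E$-lattice $\Lambda\subseteq V$, and put $X\coloneqq X_\Gamma$.

\subsection{Kuga varieties}\label{ss:kuga}

\begin{construction}\label{co:abelian}
Let $\Phi$ be a CM type of $E$ containing $\tau_0$, so that $V\otimes_\Q\R=\bigoplus_{\tau\in\Phi}V_\tau$. For $z\in\D$, let $J_z$ be the complex structure that acts by $-\sqrt{-1}$ on $z$, and by $\sqrt{-1}$ on $z^\perp\subseteq V_{\tau_0}$ and on $V_\tau$ for $\tau\in\Phi\setminus\{\tau_0\}$. These complex structures vary holomorphically with $z$. They are polarized by $\tr_{E/\Q}\delta(\ ,\ )$ for a purely imaginary $\delta\in E$ with suitable signs. The quotient by $\Gamma$ of the family of tori $(V\otimes_\Q\R)/\Lambda$ is therefore a projective abelian scheme $A_\Phi\to X$.
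\end{construction}

\begin{definition}
A \emph{Kuga variety} over $X$ is an abelian scheme of the form
\[
Y=A_{\Phi_1}\times_X\cdots\times_XA_{\Phi_m}\times B,
\]
where $\Phi_1,\dots,\Phi_m$ are CM types containing $\tau_0$ and $B$ is a CM abelian variety.
\end{definition}

Fix such a $Y$. Put $H\coloneqq V^{\oplus m}\oplus\rH_1(B,\Q)$, with $G$ acting trivially on the last summand. The $j$-th homology of the fibers of $Y\to X$ is the local system $R_j\coloneqq\bigwedge_\Q^jH$. Fiberwise multiplication by $2$ acts on $R_j$ by $2^j$. Hence the Leray spectral sequence degenerates, and the eigenspaces of this multiplication give a decomposition
\begin{equation}\label{eq:leray}
\rH_w(Y,\Q)=\bigoplus_{i+j=w}\rH_i(X,R_j).
\end{equation}
Such a decomposition exists for every abelian scheme, and it is compatible with homomorphisms of abelian schemes lying over morphisms of the bases.

\begin{construction}\label{co:special}
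Let $L\subseteq V$ be a totally positive definite $E$-subspace of dimension $j\leq n$. Let $\D_L\subseteq\D$ be the set of lines orthogonal to $L$. Put
\[
\Gamma_L\coloneqq\Gamma\cap\SU(L^\perp),\qquad Z_L\coloneqq\Gamma_L\backslash\D_L,
\]
and let $\iota_L\colon Z_L\to X$ be the natural finite morphism. If $j<n$, then $Z_L$ is a ball quotient of the same kind as $X$, attached to $L^\perp$. If $j=n$, then it is a point.

For $z\in\D_L$, the complex structure $J_z$ preserves $L\otimes_\Q\R$, and its restriction does not depend on $z$. Thus $(L\otimes_\Q\R)/(L\cap\Lambda)$ is an abelian variety $B_{L,\Phi}$, isogenous to a power of one of CM type $(E,\Phi)$. Put $B_L\coloneqq B_{L,\Phi_1}\times\cdots\times B_{L,\Phi_m}\times B$. Since $\Gamma_L$ acts trivially on $L$, we obtain a homomorphism of abelian schemes $Z_L\times B_L\to Y$ over $\iota_L$.

Finally, put
\[
R_L\coloneqq\rH_j(B_L,\Q)=\textstyle\bigwedge_\Q^j\bigl(L^{\oplus m}\oplus\rH_1(B,\Q)\bigr)\subseteq R_j,
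\]
and let $e_L\in\End(R_j)$ be the projector onto $R_L$ induced by $V=L\oplus L^\perp$. It is fixed by $\Gamma_L$, and $e_{gL}=ge_Lg^{-1}$ for $g\in G(\Q)$.
\end{construction}

\subsection{The average of a special class}\label{ss:average}

Let $M$ be a finite-dimensional algebraic representation of $G_\C$. The group $G(\Q)$ acts on
\[
\bH^i(M)\coloneqq\varinjlim_{\Gamma'}\rH^i(X_{\Gamma'},M),
\]
where $\Gamma'$ runs over all levels, and the $\Gamma'$-invariant subspace is $\rH^i(X_{\Gamma'},M)$. Choose a $G(\R)$-invariant hermitian metric on the bundle $\D\times M$. The $L^2$-product of harmonic forms on $X_{\Gamma'}$, divided by the volume of $X_{\Gamma'}$, is a $G(\Q)$-invariant inner product on $\bH^i(M)$. For $\xi\in\bH^i(M)$, let $\xi^\natural$ be its orthogonal projection to the finite-dimensional space of $G(\Q)$-invariants.

The next lemma is the averaging principle of \cite{Ven01}, with coefficients.

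\begin{lemma}\label{le:average}
Let $\xi\in\bH^i(M)$.
\begin{enumerate}
\item The class $\xi^\natural$ is a finite linear combination of $G(\Q)$-translates of $\xi$.
\item We have $\lambda(\xi)=\lambda(\xi^\natural)$ for every $G(\Q)$-invariant linear form $\lambda$ on $\bH^i(M)$.
\item If $i=2j$, then $\xi^\natural\in\kappa^j\otimes M^G$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\bH^i(M)=N\oplus N^\perp$ for every $G(\Q)$-submodule $N$. Take a class of level $\Gamma'$, and subtract its orthogonal projection to the finite-dimensional space $N^{\Gamma'}$. The difference is $\Gamma'$-invariant and orthogonal to $N^{\Gamma'}$. Every element of $N$ has a finite $\Gamma'$-orbit, so averaging over the orbit shows that the difference is orthogonal to $N$.

For (1), take for $N$ the submodule generated by $\xi$. The space of invariants is the orthogonal sum of its intersections with $N$ and $N^\perp$, so $\xi^\natural\in N$.

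For (2), let $N_0$ be the orthogonal complement of the invariants. The orthogonal complement of $N_0\cap\ker\lambda$ in $N_0$ is a submodule on which $\lambda$ is injective. It therefore consists of invariants, and is zero. Thus $\lambda$ vanishes on $N_0$.

For (3), the harmonic representative of $\xi^\natural$ is invariant under $G(\Q)$, which is dense in $G(\R)$. So $\xi^\natural$ comes from the complex of $G(\R)$-invariant $M$-valued forms on $\D$. This complex computes the relative Lie algebra cohomology of $M$, to which nontrivial irreducible summands of $M$ do not contribute, by Wigner's lemma \cite[Chapter~I]{BW00}. For the trivial representation one gets the cohomology of the compact dual $\mathbb P^n$, which is spanned by the powers of $\kappa$.
\end{proof}

For the rest of this section, fix $0\leq j\leq n$ and put $R\coloneqq R_j\otimes\C$. The letter $L$ always denotes a totally positive definite subspace of dimension $j$. Such subspaces exist, by diagonalizing the hermitian form.

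\begin{lemma}\label{le:invertible}
For every $L$, there is a unique $\bar e_L\in\End_G(R)$ such that $\tr(u\bar e_L)=\tr(ue_L)$ for all $u\in\End_G(R)$. It is invertible.
\end{lemma}

\begin{proof}
Fix a CM type $\Phi$. The hermitian form identifies $V_{\bar\tau}$ with $V_\tau^\vee$, so that
\[
G_\C=\prod_{\tau\in\Phi}\mathrm{SL}(V_\tau),\qquad V\otimes_\Q\C=\bigoplus_{\tau\in\Phi}(V_\tau\oplus V_\tau^\vee).
\]
Here $L_{\bar\tau}$ becomes the annihilator of $(L^\perp)_\tau$, and $(L^\perp)_{\bar\tau}$ that of $L_\tau$. For each $\tau\in\Phi$, choose a \emph{positive definite} hermitian form on $V_\tau$ for which $L_\tau$ and $(L^\perp)_\tau$ are orthogonal. These forms define a maximal compact subgroup $U\subseteq G(\C)$. Together with any inner product on $\rH_1(B,\C)$, they also define a $U$-invariant inner product on $R$, for which $e_L$ is an orthogonal projector. The operator
\[
\bar e_L\coloneqq\int_Uge_Lg^{-1}\,\mathrm dg\qquad(\text{with }U\text{ of volume }1)
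\]
commutes with $G$ and has the required traces. Uniqueness holds because $\End_G(R)$ is stable under taking adjoints.

Since $\bar e_L$ is an average of orthogonal projectors, its kernel is orthogonal to $gR_L$ for every $g\in U$. As $U$ is Zariski dense in $G(\C)$, it remains to show that the subspaces $g(R_L\otimes\C)$ for $g\in G(\C)$ span $R$.

The space $R$ is spanned by products $x_1\wedge\cdots\wedge x_j$ in which each $x_s$ lies in a single summand of $H\otimes\C$, that is, in a copy of some $V_\tau$, in a copy of some $V_\tau^\vee$, or in $\rH_1(B,\C)$. Fix the summand of each $x_s$. It suffices to treat a Zariski dense set of tuples $(x_s)$. For a given $\tau$, the tuple contains at most $j$ vectors of $V_\tau$ and at most $j$ vectors of $V_\tau^\vee$. For a general tuple, these can be completed to $y_1,\dots,y_j\in V_\tau$ and $y_1^\vee,\dots,y_j^\vee\in V_\tau^\vee$ whose pairing matrix is invertible. Then some $g_\tau\in\mathrm{SL}(V_\tau)$ carries $L_\tau$ to the span of the $y_s$, and $(L^\perp)_\tau$ to the common kernel of the $y_s^\vee$. With $g=(g_\tau)_\tau$, we have $x_1\wedge\cdots\wedge x_j\in g(R_L\otimes\C)$.
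\end{proof}

\begin{definition}
Regard $e_L$ as an element of $\rH^0(Z_L,\iota_L^*\End(R))$. The \emph{special class} of $L$ is its Gysin image
\[
\xi_{L,\Gamma}\coloneqq\iota_{L*}(e_L)\in\rH^{2j}(X_\Gamma,\End(R)).
\]
The same formula defines $\xi_{L,\Gamma'}$ at every level $\Gamma'$.
\end{definition}

\begin{proposition}\label{pr:average}
There is an invertible $e\in\End_G(R)$ such that $\kappa^j\otimes e$ is a finite linear combination of special classes $\xi_{L,\Gamma}$ in $\rH^{2j}(X,\End(R))$.
\end{proposition}

\begin{proof}
Fix one subspace $L$. By Lemma \ref{le:average}(3), we have $\xi_{L,\Gamma}^\natural=\kappa^j\otimes e$ for some $e\in\End_G(R)$. For $u\in\End_G(R)$, the formula
\[
\lambda_u(\xi)\coloneqq\Bigl(\int_{X_{\Gamma'}}\kappa^n\Bigr)^{-1}\int_{X_{\Gamma'}}\tr(u\xi)\cup\kappa^{n-j}
\]
does not depend on the level $\Gamma'$ of $\xi$, and defines a $G(\Q)$-invariant linear form on $\bH^{2j}(\End(R))$. Lemma \ref{le:average}(2) gives
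\[
\tr(ue)=c\cdot\tr(ue_L),\qquad c\coloneqq\Bigl(\int_X\kappa^n\Bigr)^{-1}\int_{Z_L}\iota_L^*\kappa^{n-j}>0.
\]
By Lemma \ref{le:invertible}, $e=c\,\bar e_L$ is invertible.

For $g\in G(\Q)$ we have $g\,\xi_{L,\Gamma}=\xi_{gL,g\Gamma g^{-1}}$. The pullback of a special class to a smaller level is a finite sum of special classes, indexed by the components of the inverse image of the special subvariety. Hence Lemma \ref{le:average}(1) expresses $\kappa^j\otimes e$ as a linear combination of classes $\xi_{L',\Gamma'}$ at a single level $\Gamma'\subseteq\Gamma$. Now push this relation forward to $X$. The class $\kappa^j\otimes e$ is multiplied by $[\Gamma:\Gamma']$, and $\xi_{L',\Gamma'}$ is sent to a multiple of $\xi_{L',\Gamma}$.
\end{proof}

\subsection{The Lefschetz theorem}\label{ss:lefschetz}

In view of \eqref{eq:leray}, the following statement implies Theorem \ref{th:intro_lefschetz}.

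\begin{theorem}\label{th:lefschetz}
If $i+j\leq n$, then the morphisms $Z_L\times B_L\to Y$ induce a surjection
\[
\bigoplus_{\dim L=j}\rH_i(Z_L,\Q)\otimes\rH_j(B_L,\Q)\longrightarrow\rH_i(X,R_j).
\]
\end{theorem}

\begin{proof}
We may extend scalars to $\C$. Put $R\coloneqq R_j\otimes\C$ and $t\coloneqq2n-2j-i$. Under Poincar\'e duality on $Z_L$ and on $X$, the map in the statement becomes the sum of the Gysin maps
\[
\iota_{L*}\colon\rH^t(Z_L,\C)\otimes R_L\longrightarrow\rH^{2n-i}(X,R).
\]
Let $I$ be its image. Form cup products by means of the action $\End(R)\otimes R\to R$. For $\alpha\in\rH^t(X,R)$, the projection formula gives
\[
\xi_{L,\Gamma}\cup\alpha=\iota_{L*}(e_L\cdot\iota_L^*\alpha)\in I.
\]
By Proposition \ref{pr:average}, $I$ contains $\kappa^j\cup e\alpha$ for every $\alpha$. Since $e$ is invertible, $I$ contains $\kappa^j\cup\rH^t(X,R)$.

The local system $R$ underlies a polarizable variation of Hodge structures, so the hard Lefschetz theorem \cite[Lemma~2.6]{Sim92} gives $\rH^{2n-i}(X,R)=\kappa^{n-i}\cup\rH^i(X,R)$. As $j\leq n-i$, this is contained in $\kappa^j\cup\rH^t(X,R)$.
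\end{proof}

\section{Ball quotients with constant coefficients}\label{ss:3}

We now express the cohomology of $X_\Gamma$ in low degrees through the canonical class and one-forms. The underlying factorization of theta cocycles is due to Bergeron, Millson and Moeglin \cite{BMM16}, and Stover \cite{Sto25} deduced from their work that classes of low degree become sums of products of one-forms on a congruence cover. We include a proof, since we need the statement for each bidegree separately.

In \S\ref{ss:theta} and \S\ref{ss:fock}, we fix integers $a,b\geq0$ such that
\begin{equation}\label{eq:range}
r\coloneqq a+b\geq1,\qquad r+\max\{a,b\}\leq n.
\end{equation}
In particular $r<n$.

\subsection{Theta lifts}\label{ss:theta}

Write $\A$ for the ad\`eles of $F$, and $\mathcal A$ for the space of automorphic forms on the compact quotient $\U(V)(F)\backslash\U(V)(\A)$. Choose a base point $V_-\in\D$, with orthogonal complement $V_+$. Put $K_{v_0}\coloneqq\U(V_+)\times\U(V_-)$, put $K_v\coloneqq\U(V)(F_v)$ at the other real places, and let $K$ be the product of these groups. The holomorphic and antiholomorphic tangent spaces at the base point are
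\[
\p^+=V_+\otimes V_-^\vee,\qquad\p^-=V_+^\vee\otimes V_-.
\]
Let $\mu\subseteq\bigwedge^a\p^+\otimes\bigwedge^b\p^-$ be the primitive subspace. It is the irreducible representation of $K_{v_0}$ of highest weight
\begin{equation}\label{eq:mu}
(\underbrace{1,\dots,1}_a,\underbrace{0,\dots,0}_{n-r},\underbrace{-1,\dots,-1}_b\,;\ b-a).
\end{equation}
We regard it as a representation of $K$ that is trivial on the other factors.

Let $\mathcal H$ be the space of primitive harmonic $(a,b)$-forms on the Shimura varieties of $\U(V)$, in the limit over all levels. By Matsushima's formula and \cite[Chapter~VI]{BW00}, there is an irreducible unitary representation $A(a,b)$ of $\U(n,1)$, containing $\mu$ once, such that
\[
\mathcal H=\bigoplus_\pi\Hom_K(\mu,\pi).
\]
Here $\pi$ runs over those members of a decomposition of $\mathcal A$ into irreducible subspaces for which $\pi_{v_0}\simeq A(a,b)$ and the other archimedean components are trivial. We say that an irreducible subspace with these archimedean components has \emph{type $(a,b)$}.

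Let $W$ be a skew-hermitian space over $E$. By a \emph{Weil representation for $W$} we mean the Weil representation $\omega$ of $\U(V)(\A)\times\U(W)(\A)$ for some choice of additive and splitting characters, twisted by an automorphic character of $\U(V)(\A)$. It comes with theta functions $\theta(g,h;\phi)$ for $\phi\in\omega$.

\begin{theorem}[{\cite[\S7]{BMM16}}]\label{th:bmm}
Let $\pi\subseteq\mathcal A$ be an irreducible subspace of type $(a,b)$. Then there are a skew-hermitian space $W$ of dimension $r$ and a Weil representation for $W$ such that $\pi$ is not orthogonal to all the functions $\theta(\,\cdot\,,h;\phi)$.
\end{theorem}

The hypothesis in \cite{BMM16} is written as $3(a+b)+|a-b|<2(n+1)$, which is equivalent to the second inequality in \eqref{eq:range}. We will use no further information about $W$.

\subsection{An archimedean computation}\label{ss:fock}

Let $\omega$ be a Weil representation for a space $W$, and let $v$ be a real place of $F$. If $v\neq v_0$, we put $V_+\coloneqq V\otimes_FF_v$ and $V_-\coloneqq0$ in this section. The Fock model of $\omega_v$ is the graded space
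\[
\cF_v=\Sym\bigl(V_+\otimes\C^{r_1}\oplus V_+^\vee\otimes\C^{r_2}\oplus V_-^\vee\otimes\C^{r_1}\oplus V_-\otimes\C^{r_2}\bigr),
\]
where $(r_1,r_2)$ is the suitably normalized signature of $W$ at $v$. The group $K_v$ acts by the natural action multiplied by
\[
{\det}_{V_+}^{\,t_v}\cdot{\det}_{V_-}^{\,t_v-r_1+r_2}
\]
for an integer $t_v$ depending on $\omega$. We use three standard facts.
\begin{itemize}
\item[(F1)] An irreducible representation of $\U(V_+)$ occurs in $\Sym(V_+\otimes\C^{r_1}\oplus V_+^\vee\otimes\C^{r_2})$ only if its highest weight has at most $r_1$ positive and at most $r_2$ negative entries \cite{KV78}.
\item[(F2)] Every $K_v$-isotypic subspace of $\cF_v$ is generated, under the Lie algebra of $\U(W)(F_v)$, by its part of lowest degree \cite[\S\S3--4]{How89}.
\item[(F3)] If $v=v_0$ and $r_2=0$, then $\p^-$ lowers the degree by two. If $v=v_0$ and $r_1=0$, then the same holds for $\p^+$.
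\end{itemize}

\begin{lemma}\label{le:fock}
Suppose that $\dim W=r$.
\begin{enumerate}
\item If $v\neq v_0$ and $\cF_v$ contains the trivial representation of $K_v$, then $t_v=0$, and the invariants of lowest degree are the constants.
\item If $\cF_{v_0}$ contains $\mu$, then $t_{v_0}=0$ and $(r_1,r_2)=(a,b)$. The $\mu$-isotypic part of lowest degree is the single copy of $\mu$ in
\[
\textstyle\bigl(\bigwedge^aV_+\otimes\bigwedge^a\C^a\bigr)\otimes\bigl(\bigwedge^bV_+^\vee\otimes\bigwedge^b\C^b\bigr)\subseteq\cF_{v_0}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (F1), because a nontrivial power of the determinant has $n+1>r$ entries of the same sign.

For (2), put $t\coloneqq t_{v_0}$, and apply (F1) to the weight obtained by subtracting $t$ from the first $n$ entries of \eqref{eq:mu}.

Suppose that $t\geq1$. This weight then has at least $n-a\geq r$ negative entries, so $(r_1,r_2)=(0,r)$. All weights of $\U(V_-)$ on $\cF_{v_0}$ are then at least $t+r>b-a$, which contradicts the occurrence of $\mu$.

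Suppose that $t\leq-1$. There are then at least $n-b\geq r$ positive entries, so $(r_1,r_2)=(r,0)$. All weights of $\U(V_-)$ are then at most $t-r<b-a$, again a contradiction.

Thus $t=0$. Now (F1) gives $r_1\geq a$ and $r_2\geq b$, and both are equalities. A copy of $\mu$ needs degree at least $a$ in $V_+$ and at least $b$ in $V_+^\vee$. By the Cauchy formula, the only copy of total degree $a+b$ is the one displayed.
\end{proof}

\subsection{Products of one-forms}\label{ss:oneforms}

\begin{proposition}\label{pr:oneforms}
Let $a,b\geq0$ satisfy $a+b+\max\{a,b\}\leq n$. For every level $\Gamma$ there is a level $\Gamma'\subseteq\Gamma$ such that the pullback of $\rH^{a,b}(X_\Gamma)$ lies in the subalgebra of $\rH^\bullet(X_{\Gamma'},\C)$ generated by $\kappa$ and $\rH^1(X_{\Gamma'},\C)$.
\end{proposition}

\begin{proof}
By the Lefschetz decomposition, it suffices to treat primitive classes under the assumption \eqref{eq:range}. After shrinking $\Gamma$, the variety $X_\Gamma$ is a connected component of a Shimura variety of $\U(V)$, so we may work with $\mathcal H$. Call a form \emph{decomposable} if it is a wedge product of $a$ holomorphic and $b$ antiholomorphic one-forms, of any level. Such forms are closed. We claim that their orthogonal projections span $\mathcal H$.

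Granting the claim, every primitive class is a sum of decomposable classes and an element of $\kappa\cup\rH^{a-1,b-1}$, at a suitable level. The proposition then follows by induction on $a+b$.

Suppose that the claim fails. The projections span a submodule of the admissible unitary $\U(V)(\A_f)$-module $\mathcal H$, so its orthogonal complement contains an irreducible submodule. Hence there is an irreducible $\pi\subseteq\mathcal A$ of type $(a,b)$ such that
\begin{equation}\label{eq:orthogonal}
\Hom_K(\mu,\pi)\text{ is orthogonal to all decomposable forms.}
\end{equation}
Take $W$ and $\omega$ from Theorem \ref{th:bmm}. Write $W$ as an orthogonal sum of lines $W_1,\dots,W_r$, and take Fock models compatible with this decomposition. For $\phi\in\omega$ and $h\in\U(W)(\A)$, let $P(\phi)(h)$ be the orthogonal projection of $\theta(\,\cdot\,,h;\phi)$ to the closure of $\pi$. The map $P$ is nonzero and equivariant for both groups.

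By continuity, $P$ is nonzero on $\bigotimes_{v\mid\infty}\cF_v\otimes\omega_f$, where $\omega_f$ is the finite part of $\omega$. Since $\pi$ is irreducible and contains $\mu$, the map $P$ is nonzero on the $\mu$-isotypic subspace. Let $\Psi$ be the tensor product of the parts of lowest degree described in Lemma \ref{le:fock}; it is one copy of $\mu$. By (F2),
\begin{equation}\label{eq:nonzero}
P(\Psi\otimes\omega_f)\neq0.
\end{equation}
The same lemma shows that $t_v=0$ at every real place, and that $W$ has signature $(a,b)$ at $v_0$.

As a representation of $\U(V)(\A)$, we have $\omega=\omega_1\otimes\cdots\otimes\omega_r$ with $\omega_s$ a Weil representation for $W_s$, and
\[
\theta(g,1;\phi_1\otimes\cdots\otimes\phi_r)=\prod_{s=1}^r\theta(g,1;\phi_s).
\]
Every character of $\U(1)(F\otimes\R)$ extends to an automorphic character. Twisting the factors by characters with trivial product, we may therefore assume that each $\omega_s$ has $t_v=0$ at every real place.

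Suppose that $W_s$ has signature $(1,0)$ at $v_0$. The subspace $V_+$ of degree one in its Fock model is then isomorphic to $\p^+$ under $K_{v_0}$, and it is annihilated by $\p^-$ by (F3). Tensor it with the constants at the other real places and with any $\phi_{s,f}\in\omega_{s,f}$. The resulting theta functions form an element of $\Hom_K(\p^+,\mathcal A)$ annihilated by $\p^-$, that is, a holomorphic one-form $\eta_s$. If $W_s$ has signature $(0,1)$ at $v_0$, the subspace $V_+^\vee$ gives an antiholomorphic one-form $\eta_s$ in the same way.

By Lemma \ref{le:fock}(2), the element
\[
\psi\longmapsto\theta\bigl(\,\cdot\,,1;\psi\otimes\phi_{1,f}\otimes\cdots\otimes\phi_{r,f}\bigr)
\]
of $\Hom_K(\Psi,\mathcal A)$ is, up to a nonzero constant, the primitive part of $\eta_1\wedge\cdots\wedge\eta_r$. By \eqref{eq:orthogonal}, its projection to $\pi$ vanishes. Thus $P(\phi)(1)=0$ for all $\phi\in\Psi\otimes\omega_f$.

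The space $\Psi\otimes\omega_f$ is stable under $\U(W)(\A_f)$, and $P(\phi)$ is left invariant under $\U(W)(F)$. So $P(\phi)$ vanishes on $\U(W)(F)\cdot\U(W)(\A_f)$, which is dense in $\U(W)(\A)$ by real approximation. This contradicts \eqref{eq:nonzero}, and the claim follows.
\end{proof}

\section{Proof of main results}\label{ss:4}

\subsection{Homology coming from CM abelian varieties}\label{ss:cm}

Let $Y$ be a smooth projective complex variety and $A$ an abelian variety. A cycle $\gamma$ of dimension $\dim A+c$ on $A\times Y$ induces a map $\gamma_*\colon\rH_{w-2c}(A,\Q)\to\rH_w(Y,\Q)$, which raises Hodge types by $(c,c)$.

\begin{definition}
We denote by $\rC_w(Y)$ the sum of the images of the maps $\gamma_*$, over all CM abelian varieties $A$, all integers $c$ and all cycles $\gamma$.
\end{definition}

This is a sub-Hodge structure of $\rH_w(Y,\Q)$. These subspaces are preserved by pushforward and by exterior products, and $\rC_w(A)=\rH_w(A,\Q)$ for a CM abelian variety $A$. For dimension reasons, finitely many triples $(A_\alpha,c_\alpha,\gamma_\alpha)$ give a surjection
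\begin{equation}\label{eq:surjection}
\sum_\alpha\gamma_{\alpha*}\colon\bigoplus_\alpha\rH_{w-2c_\alpha}(A_\alpha,\Q)\longrightarrow\rC_w(Y).
\end{equation}

\begin{lemma}\label{le:base}
If $a+b+\max\{a,b\}\leq n$, then $\rH_{a,b}(X_\Gamma)\subseteq\rC_{a+b}(X_\Gamma)\otimes\C$.
\end{lemma}

\begin{proof}
The case $a=b=0$ is clear, and otherwise $n\geq2$. For $n\geq2$, the Albanese variety of $X_{\Gamma'}$ has complex multiplication at every level $\Gamma'$, by \cite[Theorem~1.1]{Liu21}; the case $n=2$ goes back to \cite{MR92}.

By the hard Lefschetz theorem, $\rH_{a,b}(X_\Gamma)=\kappa^{n-a-b}\cup\rH^{b,a}(X_\Gamma)$. Apply Proposition \ref{pr:oneforms} to $\rH^{b,a}(X_\Gamma)$. Let $\rho\colon X_{\Gamma'}\to X_\Gamma$ be the resulting cover, and $f\colon X_{\Gamma'}\to\Alb(X_{\Gamma'})$ an Albanese morphism. Since $\rho_*\rho^*$ is multiplication by $\deg\rho$, every class in $\rH_{a,b}(X_\Gamma)$ is a sum of classes $\rho_*(\kappa^t\cup f^*y)$ with $y\in\rH^\bullet(\Alb(X_{\Gamma'}),\C)$. Each map $y\mapsto\rho_*(\kappa^t\cup f^*y)$ is induced by an algebraic correspondence.
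\end{proof}

From now on, $Y$ is a Kuga variety over $X=X_\Gamma$, of dimension $N$.

\begin{theorem}\label{th:main}
If $p+q+\max\{p,q\}\leq n$, then $\rH_{p,q}(Y)\subseteq\rC_{p+q}(Y)\otimes\C$.
\end{theorem}

\begin{proof}
We have $p+q\leq n$, and the map in Theorem \ref{th:intro_lefschetz} is a morphism of Hodge structures. Hence $\rH_{p,q}(Y)$ is spanned by the images of the spaces
\[
\rH_{a,b}(Z_L)\otimes\rH_{p-a,q-b}(B_L),\qquad 0\leq a\leq p,\quad 0\leq b\leq q,
\]
where $L$ has dimension $j=p+q-a-b$. For these indices,
\[
a+b+\max\{a,b\}\leq(p+q-j)+\max\{p,q\}\leq n-j=\dim Z_L.
\]
Therefore $\rH_{a,b}(Z_L)\subseteq\rC_{a+b}(Z_L)\otimes\C$. This is clear if $Z_L$ is a point, and is Lemma \ref{le:base} for the hermitian space $L^\perp$ otherwise. Since $B_L$ has complex multiplication, the space above lies in $\rC_{p+q}(Z_L\times B_L)\otimes\C$, and its image lies in $\rC_{p+q}(Y)\otimes\C$.
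\end{proof}

\begin{remark}
By the K\"unneth formula, the theorem also holds for finite products of Kuga varieties over ball quotients of dimension at least $n$, possibly attached to different CM fields. So do the corollaries below, with the same proofs.
\end{remark}

\subsection{The Hodge conjecture}\label{ss:hodge}

We use the following result. Its first assertion is the main theorem of \cite{OAI26}. The other two, also recorded there, follow from the first by the work of Hazama \cite{Haz03} and Abdulali \cite{Abd05}, and of Milne \cite{Mil99}, respectively.

\begin{theorem}[\cite{OAI26}]\label{th:cm}
Every rational Hodge class on a complex CM abelian variety is algebraic. The generalized Hodge conjecture holds for complex CM abelian varieties. The Tate conjecture holds, in every codimension, for abelian varieties over finite fields.
\end{theorem}

\begin{corollary}\label{co:hodge}
Suppose that $w+s\leq n$. Let $M\subseteq\rH_w(Y,\Q)$ be a sub-Hodge structure whose types $(p,q)$ satisfy $p,q\leq s$. Then $M$ lies in the image of $\rH_w(T,\Q)$ for a closed algebraic subset $T\subseteq Y$ of dimension at most $s$. In particular, if $3k\leq n$, then every Hodge class in $\rH_{2k}(Y,\Q)$ is algebraic.
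\end{corollary}

\begin{proof}
Every type of $M$ satisfies the hypothesis of Theorem \ref{th:main}, so $M\subseteq\rC_w(Y)$. Polarizable Hodge structures are semisimple, so \eqref{eq:surjection} has a section over $M$ that respects Hodge structures. Let $M_\alpha$ be the projection of its image to the summand indexed by $\alpha$. Then $M\subseteq\sum_\alpha\gamma_{\alpha*}M_\alpha$, and the types $(p,q)$ of $M_\alpha$ satisfy $p,q\leq s-c_\alpha$.

By Theorem \ref{th:cm}, $M_\alpha$ is supported on a closed subset of $A_\alpha$ of dimension at most $s-c_\alpha$. By \cite[8.2.8]{Del74}, it comes from the homology of a resolution $T_\alpha$ of that subset. The pullback of $\gamma_\alpha$ to $T_\alpha\times Y$ is represented by a cycle of dimension at most $s$. We take for $T$ the union of the projections to $Y$ of the supports of these cycles.

The last assertion is the case $w=2k$ and $s=k$.
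\end{proof}

The next statement does not depend on Theorem \ref{th:cm}.

\begin{corollary}\label{co:motivated}
If $3k\leq n$, then every Hodge class in $\rH^{2k}(Y,\Q)$ is motivated in the sense of Andr\'e, and hence absolute Hodge.
\end{corollary}

\begin{proof}
Let $x$ be such a class, and $h$ an ample class on $Y$. By Theorem \ref{th:main} and semisimplicity, $h^{N-2k}\cup x$ is the image under \eqref{eq:surjection} of Hodge classes on abelian varieties. These are motivated \cite[Th\'eor\`eme~0.6.2]{And96}. The inverse of the Lefschetz isomorphism preserves motivated classes, so $x$ is motivated.
\end{proof}

\begin{remark}\label{re:odd}
Corollary \ref{co:hodge} does cover nonzero classes of odd degree over the base. Take $n\geq6$. For sufficiently small $\Gamma$, the summand $M=\rH_1(X,V)$ of $\rH_2(A_\Phi,\Q)$ is nonzero \cite[Chapter~VIII]{BW00}. By Theorem \ref{th:lefschetz}, $M$ is a quotient of $\rH_2(B,\Q)$, where $B$ is a finite product of CM abelian varieties $\Alb(Z_L)\times B_{L,\Phi}$ with $\dim L=1$. For $Y=A_\Phi\times B$, the subspace $M\otimes\rH_2(B,\Q)$ of $\rH_1(X,R_3)$ then contains nonzero Hodge classes, and the corollary represents them by algebraic surfaces.
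\end{remark}

\subsection{The Tate conjecture}\label{ss:tate}

Let $Y_0$ be a model of $Y$ over a number field $K_0\subseteq\C$; such models exist by the theory of canonical models. For a smooth projective variety of dimension $N$ over a number field or a finite field, the Tate conjecture for $k$-dimensional cycles is the following statement. For every prime $\ell$ different from the characteristic, the Galois invariants in the geometric cohomology group $\rH^{2N-2k}(-,\Q_\ell(N-k))$ are spanned by classes of algebraic cycles. By taking traces, it is enough to represent each invariant class over a finite extension.

\begin{corollary}\label{co:tate}
Let $Y_0$ be as above.
\begin{enumerate}
\item If $3k\leq n$, then the Tate conjecture holds for $k$-dimensional cycles on $Y_0$.
\item Let $Y_v$ be the special fiber of a smooth projective model of $Y_0$ at a finite place $v$ of $K_0$. If $4k\leq n$, then the Tate conjecture holds for $k$-dimensional cycles on $Y_v$.
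\end{enumerate}
\end{corollary}

\begin{proof}
Take $w=2k$ in \eqref{eq:surjection}. CM abelian varieties are defined over $\overline\Q$, and every complex cycle on a variety over $\overline\Q$ is algebraically equivalent to one defined over $\overline\Q$. After enlarging $K_0$, we may thus assume that all $A_\alpha$ and $\gamma_\alpha$ are defined over $K_0$, and that the $A_\alpha$ have good reduction everywhere.

For (1), let $Q$ be the cokernel of $\sum_\alpha\gamma_{\alpha*}$ in $\rH_{2k}(Y,\Q)$. Its $\ell$-adic realization $Q_\ell$ is a quotient of the Galois module $\rH^{2N-2k}(Y_{0,\overline\Q},\Q_\ell(N-k))$. By Theorem \ref{th:main}, $Q$ has no component of type $(k,k)$. The Hodge--Tate decomposition \cite{Fal88} is compatible with algebraic correspondences, so $0$ is not a Hodge--Tate weight of $Q_\ell$ at any place above $\ell$. Hence $Q_\ell$ has no nonzero invariants, and every Galois invariant class lies in $\rC_{2k}(Y)\otimes\Q_\ell$.

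The Galois action on the cohomology of $A_\alpha$ is semisimple, so such a class lifts to Galois invariant classes on the $A_\alpha$. By Pohlmann's theorem \cite{Poh68}, these are $\Q_\ell$-linear combinations of Hodge classes. They are algebraic by Theorem \ref{th:cm}, and so are their images in $Y$.

For (2), every type $(p,q)$ with $p+q=2k$ satisfies $p+q+\max\{p,q\}\leq4k\leq n$. Thus $\rC_{2k}(Y)=\rH_{2k}(Y,\Q)$. Specialize the cycles $\gamma_\alpha$ at $v$. By smooth and proper base change, they give a Frobenius-equivariant surjection from the cohomology of the reductions of the $A_\alpha$, suitably twisted, onto the geometric cohomology of $Y_v$ in degree $2N-2k$. Frobenius acts semisimply on the source. Every invariant class therefore lifts to invariant classes on abelian varieties over a finite field, which are algebraic by Theorem \ref{th:cm}.
\end{proof}

\end{document}
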